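# Sharp regularity in the dyadic model of fluid motion using barrier functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dyadic model of the Navier–Stokes and Euler equations, with nonlinearity of order $\beta$, using vector barrier functions. For the viscous model, smooth solutions were known to be global for $\beta\le 5/2$ and nonnegative data, and blow-up was known for $\beta>3$. We close this gap: for every $\beta\le 3$, every Leray–Hopf solution is smooth at all positive times, with no condition on the size or sign of the data. For the inviscid model with $\beta=5/2$, we prove that nonnegative solutions of finite energy immediately acquire the Onsager regularity $5/6$. This confirms a conjecture of Cheskidov and Zaya, including its endpoint. Both results follow from explicit inequalities between consecutive shells, which can be checked by hand.

## 1 Introduction

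The dyadic model is the infinite system

$$\dot X_n=-\nu\lambda_n^2X_n+\lambda_{n-1}^\beta X_{n-1}^2-\lambda_n^\beta X_nX_{n+1},\qquad X_n(0)=a_n,\qquad n\ge1,\tag{1}$$

where $X_0:=0$, $\lambda_n:=\lambda^n$, $\lambda>1$, and $\nu\geq 0$. The unknown $X_n$ represents the velocity of a fluid at wavenumber $\lambda_n$, and the standard shell ratio is $\lambda=2$. The nonlinear term formally conserves energy and moves it towards large $n$. The model goes back to Desnyansky and Novikov [1] and was rediscovered by Katz and Pavlović [2]; see [3] for a survey.

Two basic questions concern the strength of this cascade. For $\nu>0$, for which $\beta$ does viscosity prevent blow-up? For $\nu=0$, how rough can a solution be? Dimensional analysis suggests the Kolmogorov–Onsager law $X_n\lesssim\lambda_n^{-\beta/3}$, and hence the threshold $\beta=3$. The difficulty is to exclude short bursts that outrun this law, which energy estimates do not detect.

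### 1.1 Background

For $\nu>0$, Katz and Pavlović [2] proved blow-up for $\beta>4$. Cheskidov [4] proved blow-up for $\beta>3$ and global regularity for $\beta\le2$. Barbato, Morandin, and Romito [5] obtained regularity for $\lambda=2$, nonnegative data, and $2<\beta\le5/2$, which includes the value $5/2$ associated with three-dimensional flows. Their method is to confine each rescaled pair $(X_n,X_{n+1})$ to a fixed planar region. To our knowledge, the range $5/2<\beta\le3$ has remained open.

For $\nu=0$ and $\lambda=2$, Barbato and Morandin [6] proved that nonnegative solutions are unique and satisfy $X_n(t)\le Ct^{-1/3}\lambda_n^{-(\beta-1)/3}$. They reached the exponent $\beta/3$ only at almost every time and with a loss of a power of $n$. For $\beta=5/2$, Cheskidov and Zaya [7] raised the exponent valid at all positive times from $1/2$ to $3/5$. They conjectured that regularization holds up to $5/6$.

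### 1.2 Motivation

Maghenem and Sanfelice [8] certify invariance of a set $\{B\le0\}$, with $B$ a vector function, by testing each component $B_i$ only at or near the part of the boundary where it vanishes. Strict inequalities there give the stronger property of *contractivity*.

Both features suit (1). A constraint on one pair of shells can be tested using the constraints on the two neighboring pairs. Moreover, strict inequalities survive small perturbations, so the constraints may vary with the shell and with time. This matters at the critical scaling, where every constant sequence is an inviscid steady state and one must gain a little from each shell to the next.

### 1.3 Contributions

In Section 3, we construct a family of contractive regions indexed by the ratio of viscosity to amplitude. Moving slowly through this family as $n$ increases leads from an arbitrarily large amplitude to one dominated by viscosity. Theorem 1 then gives global regularity for all $\lambda\ge2$ and $\beta\le3$. By [4], the range of $\beta$ is optimal.

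In Section 4, we construct a region for the inviscid model that narrows to a point at the Kolmogorov state. Theorem 2 then gives the optimal exponent $\beta/3$ at every positive time, whenever $\lambda^\beta\ge2^{5/2}$.

The use of two-shell regions is due to [5], and the formulation through vector barrier functions and contractivity follows [8]. The regions themselves, and their dependence on the shell and on time, are the new ingredients. Section 2 contains the preliminaries.

**Notation.** We write $|a|$ for the $\ell^2$ norm and $\|a\|_s^2:=\sum_n\lambda_n^{2s}a_n^2$. A sequence is *smooth* if $\|a\|_s<\infty$ for every $s$. We set $r_+:=\max\{r,0\}$. Inequalities between vectors are componentwise. The letters $w,x,y,z$ denote four consecutive rescaled shells.

## 2 Preliminaries and Basic Conditions

### 2.1 Solutions

A solution to (1) is a map $X:[0,\infty)\to\ell^2$ whose components are $\mathcal C^1$ and satisfy (1). When $\nu>0$, it is a *Leray–Hopf solution* if

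$$|X(t)|^2+2\nu\int_s^t\|X(r)\|_1^2\,dr\le|X(s)|^2\qquad\forall t\ge s\tag{2}$$

holds for $s=0$ and for almost every $s>0$.

We construct solutions from truncations of (1) to $n\le N$.

- When $\nu>0$, we set $X_{N+1}:=0$.
- When $\nu=0$ and $a\ge0$, we set $X_{N+1}:=\lambda^{-\beta/3}X_N$. Variation of constants shows that all components stay nonnegative.

In both cases $\sum_{n\le N}X_n^2$ is nonincreasing. Hence the truncated solutions are global and satisfy $|X_n(t)|\le|a|$. By the Arzelà–Ascoli theorem, a subsequence converges, componentwise and locally uniformly, to a solution to (1). Bounds that are independent of $N$ pass to this limit.

### 2.2 Barrier Functions

We use the following elementary form of the strict conditions in [8, Section 4]. Conditions of this type originate with Nagumo [9].

**Lemma 1.** *Let $\xi:[t_0,t_1]\to\mathbb R^k$ and $B:\mathbb R^k\to\mathbb R^m$ be $\mathcal C^1$, with $B(\xi(t_0))\le0$. Suppose that $\frac{d}{dt}B_i(\xi(t))<0$ whenever $B(\xi(t))\le0$ and $B_i(\xi(t))=0$. Then $B(\xi(t))\le0$ for all $t\in[t_0,t_1]$.*

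*Proof.* Let $[t_0,t_*]$ be the largest interval on which $B(\xi)\le0$. At $t_*$, each component is negative or has a negative derivative. If $t_*<t_1$, the interval can therefore be extended. ∎

### 2.3 Basic Assumptions

**Standing assumption.** In Section 3, $\nu>0$, $\lambda\ge2$, and $\beta\le3$. In Section 4, $\nu=0$, $\lambda^\beta\ge2^{5/2}$, and $a\ge0$. Throughout, $a\in\ell^2$.

## 3 Global Regularity of the Viscous Model Using Barrier Functions

**Theorem 1.** *Let $\nu>0$, $\lambda\ge2$, and $\beta\le3$.*

1. *If $\lambda_n^{\beta-2}a_n\to0$, then (1) has exactly one Leray–Hopf solution. If $a$ is smooth, this solution satisfies $\sup_{t\ge0}\|X(t)\|_s<\infty$ for every $s$.*
2. *For every $a\in\ell^2$, every Leray–Hopf solution satisfies $\sup_{t\ge t_0}\|X(t)\|_s<\infty$ for all $t_0>0$ and all $s$.*

In the variables $Y_n:=\lambda^{\beta-4}\lambda_n^{\beta-2}X_n$, system (1) reads

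$$\dot Y_n=D^n\big(Y_{n-1}^2-Y_n(\kappa Y_{n+1}+\nu)\big),\qquad D:=\lambda^2\ge4,\quad\kappa:=\lambda^{6-2\beta}\ge1.\tag{3}$$

### 3.1 Contractivity at a Fixed Scale

For $\mu\in(0,3/2]$, let $\varphi(y):=\kappa y+\mu$ and define

$$\begin{aligned}&H(x):=x^2,&&g_\mu(x):=\tfrac49+bx,\quad b:=\tfrac{4+\kappa+\mu}{9},&&\text{if }\kappa<\tfrac52,\\&H(x):=4x-3,&&g_\mu(x):=2,&&\text{if }\kappa\ge\tfrac52.\end{aligned}$$

Consider the region

$$K_\mu:=\Big\{(x,y)\in\big[-\tfrac{\mu}{10\kappa},1\big]^2:\ H(x)\le\varphi(y),\ \ y\le g_\mu(x)\Big\}.$$

When $\kappa<5/2$, we have $5/9<b<8/9$. On the interval $[-\mu/(10\kappa),1]$, whose left endpoint is at least $-3/20$, we always have $\varphi\ge9\mu/10$ and $g_\mu\ge14/45$.

**Lemma 2.** *Let $(w,x),(x,y),(y,z)\in K_\mu$, and set $F:=w^2-x\varphi(y)$ and $G:=x^2-y\varphi(z)$.*

- *(i) If $H(x)=\varphi(y)$, then $H'(x)F<D\kappa G$.*
- *(ii) If $y=g_\mu(x)$, then $DG<g_\mu'(x)F$.*

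*Proof.* **Item (i) when $\kappa<5/2$.** Since $x^2=\varphi(y)\ge9\mu/10>(\mu/10)^2$, we have $x>0$. If $y\le0$, then $G\ge x^2>0$. If $y>0$, then $z\le1$ gives

$$\kappa G\ge\kappa x^2-(x^2-\mu)(\kappa+\mu)=\mu(\kappa+\mu-x^2)>0.$$

Since $D\ge4$, it is enough to show that

$$L:=4\kappa G-2xF=4\kappa G-2xw^2+2x^4>0.$$

The constraints on $(w,x)$ give $w^2\le\min\{1,\varphi(x)\}$. If $y<0$, then

$$L\ge2x(\kappa x+x^3-\mu)\ge2x(2x^2-\mu)>0.$$

If $y\ge0$, substituting $w^2\le\varphi(x)-(\varphi(x)-1)_+$ and $x^2=\kappa y+\mu$ gives

$$L\ge2\kappa^2y(1+y-2z)+2\mu(\kappa+\mu-x)+2x(\varphi(x)-1)_+.\tag{4}$$

Let $\tau:=\kappa+\mu$. The constraint $z\le g_\mu(y)$ gives $9(1+y-2z)\ge1-(2\tau-1)y$. Also $\tau y\le\varphi(y)=x^2\le x$, so

$$(2\tau-1)y\le\tau^2y\le\tau x\le\varphi(x).$$

Since $\kappa^2y\le\kappa x^2\le5x/2$, the first term in (4) is at least $-\frac59x(\varphi(x)-1)_+$. Hence $L\ge2\mu(\kappa+\mu-x)>0$.

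**Item (i) when $\kappa\ge5/2$.** Here $x>3/4$ and

$$F\le1-x(4x-3)=(1-x)(1+4x)\le 1.$$

It is enough to show that $\kappa G>F_+$. If $y\le0$, then $\kappa G\ge\kappa x^2>1$. If $y>0$, then

$$\kappa G\ge\kappa x^2-(H(x)-\mu)(\kappa+\mu)>\kappa\big(x^2-H(x)\big)=\kappa(1-x)(3-x)\ge(1-x)(1+4x).$$

**Item (ii).** This case occurs only when $\kappa<5/2$. The constraints on $(y,z)$ give $\varphi(z)\ge y^2$, so $-G\ge y^3-x^2$. If $x<0$, then $F\ge0$ and $-G\ge(14/45)^3-(3/20)^2>0$, which proves the claim.

Let $x\ge0$. Then $w^2\ge w_0^2$, where $w_0:=(x-\frac49)_+/b$, and $\varphi(y)\le y+9b-5$. Define

$$\Phi:=4(y^3-x^2)+b\big(w_0^2-x(y+9b-5)\big).$$

Since $w_0\le x\le y$, the second summand is nonpositive. Thus $\Phi>0$ implies $G<0$, and then $bF-DG\ge\Phi>0$. It remains to prove that $\Phi>0$.

Fix $y\in[4/9,1]$, put $r:=y-4/9$, and regard $\Phi$ as a function of $b\in[5/9,8/9]$, with $x=r/b$:

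$$\Phi(b)=4y^3-\frac{4r^2}{b^2}-r(y+9b-5)+\frac{(r/b-4/9)_+^2}{b}.$$

This function is $\mathcal C^1$ and piecewise $\mathcal C^2$. The second derivative of $-4r^2/b^2$ is $-24x^2/b^2$. That of the last term is zero for $x<4/9$, and for $x>4/9$ it equals

$$\frac{12x^2-\frac{16}{3}x+\frac{32}{81}}{b^3}\le\frac{12x^2}{b^3}\le\frac{24x^2}{b^2}.$$

Hence $\Phi$ is concave in $b$. It suffices to check that $\Phi(5/9)\ge0$ and $\Phi(8/9)>0$.

For $b=5/9$ and $x=1-d\ge4/9$,

$$\Phi=\tfrac{16}{81}d+\tfrac{484}{405}d^2-\tfrac{500}{729}d^3\ge0.$$

For $b=5/9$ and $0\le x\le4/9$, we have $\Phi=4(y^3-x^2)-\frac59xy$ with $y=(4+5x)/9$. This is concave in $x$ and positive at both endpoints.

For $b=8/9$, dropping the last term gives

$$\Phi\ge4y^3-\tfrac{97}{16}y^2+\tfrac{35}{18}y+\tfrac13=\big(4y+\tfrac{27}{80}\big)\big(y-\tfrac45\big)^2+\tfrac{44}{375}-\tfrac{17}{225}y>0.\qquad∎$$

**Example 1.** For $\lambda=2$ and $\beta=3$, the two constraints are $x^2\le y+\mu$ and $9y\le4+(5+\mu)x$. At $\mu=0$, their boundaries meet at $(1,1)$. This point corresponds to the steady state $Y_n\equiv1$, where no strict inequality can hold. Every $\mu>0$ opens this corner and makes the inequalities strict.

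### 3.2 Invariance Under a Slowly Decreasing Scale

**Proposition 1.** *Suppose that $Y_n(0)\to0$. There exists $n_1$ such that, for every $N\ge n_1$, the truncated solution satisfies*

$$-\frac{\nu}{10\kappa}\le Y_n(t)\le\frac{3\nu}{4}\qquad\forall t\ge0,\quad\forall n\in\{n_1,\dots,N\}.$$

*Proof.* **Negative parts.** Choose $n_0\ge2$ such that $|Y_n(0)|\le\nu/(10\kappa)$ for all $n\ge n_0-1$. If $\kappa Y_{n+1}+\nu\ge0$ at all times, then (3) gives $Y_n(t)\ge\min\{Y_n(0),0\}$. Downward induction from $Y_{N+1}=0$ yields

$$Y_n(t)\ge-\frac{\nu}{10\kappa}\qquad\forall t\ge0,\quad\forall n\ge n_0-1.\tag{5}$$

**Enlarged regions.** For $M\ge2\nu/3$ and $\delta\ge0$, let $K(M,\delta)$ be the set of pairs $(Y,Y')\in[-\nu/(10\kappa),(1+\delta)M]^2$ such that

$$MH(Y/M)\le\kappa Y'+\nu,\qquad Y'\le Mg_{\nu/M}(Y/M).$$

Thus $K(M,0)=MK_{\nu/M}$.

The energy estimate bounds $Y_{n_0-1}$ and $Y_{n_0}$ independently of $t$ and $N$. Together with (5), this gives $M_*>2\nu/3$ such that

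$$(Y_{n_0-1}(t),Y_{n_0}(t))\in K(M_*,0)\qquad\forall t\geq 0.\tag{6}$$

We claim that some $\delta\in(0,1/10]$ has the following property. Let $M',M,M''\in[2\nu/3,M_*]$, with $M'$ and $M''$ within a factor $1+\delta$ of $M$. Suppose that

$$M(w,x)\in K(M',\delta),\qquad M(x,y)\in K(M,\delta),\qquad M(y,z)\in K(M'',\delta).$$

Then (i) and (ii) of Lemma 2 hold with $\mu=\nu/M$.

Otherwise, take counterexamples with $\delta\to0$ and pass to a convergent subsequence. In the limit, the three pairs lie in $K_\mu$, one of the two equalities holds, and the corresponding strict inequality fails. This contradicts Lemma 2.

**The barrier function.** Fix such a $\delta$ and set

$$M_n:=\max\big\{(1+\delta)^{-(n-n_0)_+/3}M_*,\ 2\nu/3\big\}.$$

Choose $n_1>n_0$ with $M_{n_1}=2\nu/3$. Let $B$ have the components

$$\begin{aligned}B_n^{1}&:=M_nH(Y_n/M_n)-\kappa Y_{n+1}-\nu,&&n_0\le n<N,\\B_n^{2}&:=Y_{n+1}-M_ng_{\nu/M_n}(Y_n/M_n),&&n_0\le n<N,\\B_n^{3}&:=Y_n-(1+\delta)M_n,&&n_0<n\le N.\end{aligned}$$

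The choice of $n_0$ gives $B\le0$ at $t=0$.

Whenever $B\le0$, we have $(Y_n,Y_{n+1})\in K(M_n,\delta)$ for all $n_0-1\le n\le N$. For $n=n_0-1$, this is (6). For $n=N$, it follows from $Y_{N+1}=0$ and $H(Y_N/M_N)<3/2=\nu/M_N$. For the other $n$, it follows from (5) and the definition of $B$.

Writing $(w,x,y,z):=(Y_{n-1},\dots,Y_{n+2})/M_n$, we have

$$\dot B^1_n=D^nM_n^2\big(H'(x)F-D\kappa G\big),\qquad\dot B_n^2=D^nM_n^2\big(DG-g_\mu'(x)F\big).$$

By the claim, each derivative is negative when the corresponding component vanishes.

If $B_n^3=0$, then $\kappa Y_{n+1}+\nu\ge M_nH(1+\delta)\ge(1+\delta)^2M_n$. Therefore

$$\dot B_n^3\le D^n(1+\delta)^2\big(M_{n-1}^2-(1+\delta)M_n^2\big)<0.$$

Lemma 1 gives $B\le0$ at all times. For $n\ge n_1$, this yields $Y_n\le(1+\delta)2\nu/3\le3\nu/4$. ∎

### 3.3 From Invariance to Regularity

*Proof of Theorem 1.* Suppose first that $Y_n(0)\to0$, and let $X$ be a limit of truncated solutions.

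**Smoothness.** Put $\omega:=9\nu/10$. For $n>n_1$, Proposition 1 gives $\kappa Y_{n+1}+\nu\ge\omega$. Hence, for $t\ge s$,

$$|Y_n(t)|\le e^{-\omega D^n(t-s)}|Y_n(s)|+\big(1-e^{-\omega D^n(t-s)}\big)\,\omega^{-1}\sup_{r\ge s}Y_{n-1}(r)^2.\tag{7}$$

The numbers $\alpha_n:=\sup_{t\ge0}|Y_n(t)|/\omega$ therefore satisfy

$$\alpha_n\le\tfrac56,\qquad\alpha_n\le\max\{|Y_n(0)|/\omega,\ \alpha_{n-1}^2\}.$$

It follows that $\alpha_n\to0$.

Next, suppose that $0\le\gamma_n\le f_n+\gamma_{n-1}^2$ for large $n$, where $\gamma_n\to0$ and $f$ is smooth. Then $\gamma$ is smooth. Indeed, for every $k$ and all large $n$,

$$\lambda_n^k\gamma_n\le\lambda_n^kf_n+\tfrac12\lambda_{n-1}^k\gamma_{n-1}.$$

If $a$ is smooth, this applies to $\gamma_n=\alpha_n$ and proves the bound in item 1.

For general $a$ with $Y_n(0)\to0$ and for $t_0>0$, take

$$\gamma_n:=\omega^{-1}\sup\{|Y_n(t)|:t\ge(1-2^{-n})t_0\}.$$

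Since $D\ge4$, (7) gives $\gamma_n\le e^{-\omega t_02^n}+\gamma_{n-1}^2$. Thus $\sup_{t\ge t_0}\|X(t)\|_s<\infty$ for every $s$.

**Uniqueness.** By Fatou's lemma, $\int_0^\infty\|X\|_1^2<\infty$. The energy flux through shell $n$ satisfies

$$\lambda_n^\beta X_n^2|X_{n+1}|\le C\lambda_n^2X_n^2,$$

so its time integral tends to zero. Hence (2) holds with equality, and $X$ is a Leray–Hopf solution.

Let $\tilde X$ be any solution with the same data that satisfies (2) for $s=0$, and put $V:=\tilde X-X$. Differentiate $\sum_{n\le N}X_n\tilde X_n$, integrate in time, and let $N\to\infty$. Each cubic term contains a factor $\lambda_n^\beta X_n$ or $\lambda_n^\beta X_{n+1}$, which is $O(\lambda_n^2)$. The series therefore converge in $L^1$ in time, and the boundary terms vanish. We obtain

$$\langle X(t),\tilde X(t)\rangle-|a|^2=\int_0^t\sum_n\Big(-2\nu\lambda_n^2X_n\tilde X_n+\lambda_n^\beta V_n(X_{n+1}V_n-X_nV_{n+1})\Big).$$

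Combining this identity with the two energy inequalities gives

$$|V(t)|^2+2\nu\int_0^t\|V\|_1^2\le C\int_0^t\sum_n(\alpha_{n-1}+\alpha_n+\alpha_{n+1})\lambda_n^2V_n^2.$$

Since $\alpha_n\to0$, all but finitely many terms on the right are absorbed on the left. Gronwall's lemma gives $V=0$, which completes item 1.

**Arbitrary data.** Let $\tilde X$ be a Leray–Hopf solution and let $t_0>0$. Choose $s\in(0,t_0)$ such that (2) holds from $s$ and $\|\tilde X(s)\|_1<\infty$. Since $\beta-2\le1$, we have $\lambda_n^{\beta-2}\tilde X_n(s)\to0$. On $[s,\infty)$, $\tilde X$ therefore coincides with the solution constructed above from the data $\tilde X(s)$. Item 2 follows. ∎

**Corollary 1.** *Let $\nu>0$ and $\lambda\ge2$. All smooth data give rise to solutions that are locally bounded in time in every norm $\|\cdot\|_s$ if and only if $\beta\le3$.*

*Proof.* Sufficiency is Theorem 1. For $\beta>3$, Cheskidov [4] proved that, given $\gamma>0$, the function $t\mapsto\|X(t)\|_{\beta/3+\gamma}^3$ fails to be locally integrable for every solution with $a\ge0$ and $\|a\|_\gamma$ large enough. The dissipation degree in [4] is $\alpha=1/\beta$. ∎

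## 4 Onsager Regularity of the Inviscid Model Using Barrier Functions

**Theorem 2.** *Let $\nu=0$ and $\lambda^\beta\ge2^{5/2}$. There is a constant $C$, depending only on $\lambda^\beta$, such that for every nonnegative $a\in\ell^2$, system (1) has a nonnegative solution with*

$$\sup_n\lambda_n^{\beta/3}X_n(t)\le C\max\big\{|a|^{2/3}t^{-1/3},\ |a|\big\}\qquad\forall t>0.\tag{8}$$

Barbato and Morandin [6] proved that the nonnegative solution of finite energy is unique for every value of $\lambda^\beta>1$. Hence (8) holds for all such solutions.

In this section, we use the variables $Y_n:=\lambda_{n-1}^{\beta/3}X_n$, for which

$$\dot Y_n=\Lambda^n\big(Y_{n-1}^2-Y_nY_{n+1}\big),\qquad\Lambda:=\lambda^{2\beta/3}\ge2^{5/3}>\tfrac{19}{6}.\tag{9}$$

The truncation becomes $Y_{N+1}=Y_N$.

### 4.1 Contractivity Away from the Kolmogorov State

Let $M:=10^8$ and $A:=10/9$. Define

$$h(x):=\begin{cases}-(1-x)^2,&x<1,\\(\sqrt x-1)^2,&x\ge1,\end{cases}\qquad g(x):=x+\frac32+\frac{10x}{5\sqrt x+3}\quad(x\ge0).$$

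Both functions are $\mathcal C^1$, and we extend $g$ affinely to $x<0$. With $u\ge0$, $p:=5u+3$, and $q:=25u^2+55u+39$, we have

$$g(u^2)=(u+1)^2-\eta(u),\qquad\eta(u):=\frac{7u-3}{10u+6}\ge-\frac12,\qquad g'(u^2)=\frac q{p^2}.$$

Let $K$ be the set of $(x,y)\in[0,M]^2$ such that

$$h(x)\le y\le g(x),\qquad M-y\le A(M-x),\qquad M-x\le A(M-y).$$

The last two constraints by themselves imply $x,y\le M$. The set $K$ contains $[0,1]^2$ and the diagonal of $[0,M]^2$.

We write each of the four constraints as $\sigma(y-\psi(x))\le0$, where $\sigma=1$ for an upper bound on $y$ and $\sigma=-1$ for a lower bound.

**Lemma 3.** *There exists $c>0$ with the following property. Let $(w,x),(x,y),(y,z)\in K$, and set $F:=w^2-xy$ and $G:=x^2-yz$. If $y=\psi(x)$ for one of the four constraints, then*

$$\sigma G\le-c(M-x),\qquad\sigma\big(\tfrac{19}{6}G-\psi'(x)F\big)\le-c(M-x).\tag{10}$$

*Proof.* For the first two constraints, compactness reduces (10) to showing that both left-hand sides are negative.

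**The face $y=h(x)$.** Write $y=u^2$ with $u\ge0$. Then $x=(u+1)^2$, $h'(x)=u/(u+1)$, $w\le(u+2)^2$, and $z\le g(u^2)$. Consequently,

$$G\ge(u+1)^2(2u+1)+u^2\eta(u)>0,\qquad F\le6u^3+23u^2+32u+16.$$

It follows that

$$\begin{aligned}12p(u+1)\big(\tfrac{19}6G-h'(x)F\big)&\ge20u^5+95u^4-164u^3-193u^2+184u+114\\&=(3u-4)^2(2u^3+16u^2+22u+7)\\&\quad+u^2\Big((2u+5)\big(u-\tfrac32\big)^2+\tfrac u2+\tfrac{19}4\Big)+2>0.\end{aligned}$$

**The face $y=g(x)$.** Write $x=u^2$ with $u\ge0$. If $u=0$, then $y=3/2$ and $z\ge h(3/2)>0$. Thus $G<0\le F$, as required.

Let $u>0$. The convex function $(\sqrt y-1)^2$ lies above its tangent at $(u+1)^2$, so $z\ge u^2-\eta u/(u+1)$. Hence

$$-G\ge u(2u+1)(u-\eta)=\frac{u(20u^3+8u^2+5u+3)}{2p}>0.$$

Since $y=(10u^3+26u^2+15u+9)/(2p)$, we obtain

$$12p^3\big(g'(x)F-\tfrac{19}6G\big)\ge uQ(u)+12pq\,w^2,\tag{11}$$

where

$$Q(u):=-1500u^6+2300u^5+2030u^4-2029u^3-837u^2+459u+513.$$

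For $u\le3/2$, positivity follows from

$$\begin{aligned}Q(u)={}&750u^5(3-2u)+50u^5+(10u-9)^2(20u^2+16u+4)\\&+u^2(30u^2-29u+23)+(189-117u).\end{aligned}$$

For $u\ge3/2$, we have $g(w)\ge u^2>100/49=g(9/49)$. Therefore $w>9/49$ and $\eta(\sqrt w)>0$, which gives $w\ge(u-1)^2$. The right-hand side of (11) is then at least

$$u^4(500u^2-1450u+1295)+u(4167u^2-4197u-783)+1404.$$

The first quadratic has negative discriminant, and the second is positive for $u\ge3/2$.

**The remaining faces.** Put $d:=M-x$. The first two constraints give $|x-y|\le2\sqrt M+3/2$. On either remaining face, $d\le10|x-y|$. Hence $x\ge0.99M$.

If $M-y=Ad$, then $z\le x$ and $w\le M-d/A$. This gives

$$G\ge(A-1)xd,\qquad AF\le(A-1)(A+2)Md.$$

Since $0.99\cdot\frac{19}6>\frac{28}9=A+2$, (10) holds.

If $M-y=d/A$, then $z\ge x$ and $w\ge M-Ad\ge0$. This gives

$$-G\ge\frac{A-1}{A}\,xd,\qquad-\frac FA\le\frac{A-1}{A}\Big(2+\frac1A\Big)Md.$$

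Since $0.99\cdot\frac{19}6>\frac{29}{10}=2+1/A$, (10) holds again. ∎

The margin in (10) vanishes only at the corner $(M,M)$. It therefore absorbs small perturbations that vanish there too.

**Proposition 2.** *There exists $e_*>0$ with the following property. Let $W_{n_0-1},\dots,W_N$ be nonnegative $\mathcal C^1$ functions on $[t_0,T]$, let $W_{N+1}:=W_N$, and suppose that*

$$\dot W_n=r_n(t)\big(W_{n-1}^2-W_nW_{n+1}+e_nW_n(M-W_{n+1})\big),\qquad n_0\le n\le N,\tag{12}$$

*where $r_n>0$, $r_{n+1}/r_n\ge19/6$, and $|e_n|\le e_*$. If $W_{n_0-1},W_{n_0}\le1$ on $[t_0,T]$ and $W_n(t_0)\le1$ for all $n$, then $W_n\le M$ on $[t_0,T]$ for all $n$.*

*Proof.* Let $B$ consist of the functions $\sigma(W_{n+1}-\psi(W_n))$, for the four constraints and for $n_0\le n<N$. Initially, $B\le0$.

Whenever $B\le0$, all the pairs $(W_n,W_{n+1})$ with $n_0-1\le n\le N$ lie in $K$. Moreover,

$$M-W_n\ge A^{n_0-n}(M-W_{n_0})>0\qquad\forall n\ge n_0.$$

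The derivative of a vanishing component is

$$r_n\sigma\Big(\frac{r_{n+1}}{r_n}\tilde G-\psi'(x)\tilde F\Big),$$

where $\tilde F:=F+e_nx(M-y)$ and $\tilde G:=G+e_{n+1}y(M-z)$.

Both perturbations are bounded by $e_*A^2M(M-x)$, and $\psi'$ is bounded on $[0,M]$. For $e_*$ small, (10) thus gives $\sigma\tilde G<0$ and $\sigma(\frac{19}6\tilde G-\psi'\tilde F)<0$. Since $r_{n+1}/r_n\ge19/6$, the derivative is negative, and Lemma 1 applies. ∎

### 4.2 From Contractivity to Regularization

*Proof of Theorem 2.* Assume $a\ne0$ and fix $T>0$. Let $n_0$ be the least integer $n\ge1$ with $\Lambda^{-3n/2}\le T|a|$. Then

$$\Lambda^{n_0/2}\le\Lambda^{1/2}\max\{1,(T|a|)^{-1/3}\}.\tag{13}$$

Set $R:=C_0T\Lambda^{n_0/2}|a|$, where $C_0$ is a large absolute constant. Consider a truncation with $N>n_0$. By (9), the functions $Z_n(t):=tY_n(t)/R$ satisfy

$$\dot Z_n=\frac{R\Lambda^n}{t}\big(Z_{n-1}^2-Z_nZ_{n+1}+\varepsilon_nZ_n\big),\qquad\varepsilon_n:=\frac{\Lambda^{-n}}{R}.$$

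Our choices give $\sum_{n\ge n_0}\varepsilon_n\le2/C_0$. The energy estimate gives $Z_n\le1/C_0$ on $[0,T]$ for all $n\le n_0$.

We now divide by a steady profile. Set $m_{N+1}=m_N:=1$ and

$$m_{n-1}:=\sqrt{m_n(m_{n+1}-\varepsilon_n/M)},\qquad n=N,\dots,n_0.$$

A geometric mean lies between its two factors. Downward induction therefore gives $1-\sum_{k>n}\varepsilon_k\le m_n\le1$, so $m_n\in[1-2/C_0,1]$ for all $n\ge n_0-1$.

The functions $W_n:=Z_n/m_n$ satisfy (12) with

$$r_n=\frac{R\Lambda^n}{t}\,\frac{m_{n-1}^2}{m_n},\qquad e_n=\frac{\varepsilon_nm_n}{Mm_{n-1}^2}.$$

For $C_0$ large, we have $|e_n|\le e_*$ and $W_{n_0-1},W_{n_0}\le1$. We also have

$$r_{n+1}/r_n\ge2^{5/3}(1-2/C_0)^3\ge19/6.$$

Finally, there are finitely many $W_n$ and each tends to zero as $t\to0$. Hence they are all at most $1$ at some $t_0\in(0,T)$.

Proposition 2 yields

$$Y_n(T)\le MR/T=MC_0\Lambda^{n_0/2}|a|\qquad\forall n\le N.$$

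By (13), this is (8) at time $T$, with a constant independent of $N$ and $T$. Passing to the limit in $N$ completes the proof. ∎

**Example 2.** For $\lambda=2$ and $\beta=5/2$, Theorem 2 gives

$$X_n(t)\le C|a|^{2/3}t^{-1/3}\,2^{-5n/6}\qquad\text{for }0<t\le1/|a|.$$

Moreover, $\|X(t)\|_s<\infty$ for all $t>0$ and all $s<5/6$. This is the regularization conjectured in [7].

**Remark 1.** The exponent $\beta/3$ cannot be increased. A bound with a larger exponent would make the flux $\lambda_n^\beta X_n^2X_{n+1}$ tend to zero, so energy would be conserved for $t>0$. However, the energy of nonnegative solutions decays to zero [10].

## 5 Conclusion

Vector barrier functions with strict boundary inequalities give two sharp results for the dyadic model.

1. For $\nu>0$ and $\lambda\ge2$, global regularity holds exactly when $\beta\le3$.
2. For $\nu=0$ and $\lambda^\beta\ge2^{5/2}$, nonnegative solutions obey the Kolmogorov–Onsager bound at every positive time.

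The assumptions cover the standard viscous model for every $\beta$ and the standard inviscid model. The proofs use the separation of time scales between consecutive shells, and they do not treat smaller shell ratios. It would be interesting to know whether the same thresholds persist as $\lambda\to1$.
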